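\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fr}{\mathfrak{r}}
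\newcommand{\rH}{\mathrm{H}}
\newcommand{\rN}{\mathrm{N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\Ad}{Ad}
\font\wncyr=wncyr10
\newcommand{\sha}{\text{\wncyr X}}

\begin{document}

\title[The Birch and Swinnerton-Dyer formula over totally real fields]{Quadratic twists and the Birch and Swinnerton-Dyer formula over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve of conductor $\fn$ over a totally real field $F$, with a prime of multiplicative reduction. We show that there is a finite set of primes, depending only on $E$, with the following property. If $p$ lies outside this set and $a_v(E)\not\equiv 0,\pm1\pmod p$ for all $v\mid p$, then the $p$-part of the Birch and Swinnerton-Dyer formula holds for every twist of $E$ of analytic rank at most one by a quadratic character of conductor prime to $p\fn$.

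The formula is the classical one, over $F$ itself and with the N\'eron period. The proof gives an exact formula for the product of two twists, and then connects an arbitrary twist by a chain of such products to one of finitely many fixed twists. As an application, we obtain the $p$-part of the formula over multiquadratic extensions of $F$ of any signature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F\neq\Q$ be a totally real field of degree $d$ and discriminant $D_F$. Let $E$ be a modular elliptic curve over $F$ of conductor $\fn$, and assume throughout that
\begin{equation}\label{mult}\tag{mult}
\text{$E$ has multiplicative reduction at a prime $\fq$ of $F$.}
\end{equation}
In particular $E$ does not have complex multiplication. This paper concerns the Birch and Swinnerton-Dyer formula for the quadratic twists of $E$ (see Theorems~\ref{thm:main} and~\ref{thm:type}).

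\subsection{The Birch and Swinnerton-Dyer formula}

For a quadratic character $\chi$ of $F$, possibly trivial, let $\ff(\chi)$ be its conductor and $E^\chi$ the corresponding twist. Put $r(\chi)=\ord_{s=1}L(E^\chi,s)$. If $r=r(\chi)\leq 1$, then $E^\chi(F)$ has rank $r$ and $\sha(E^\chi)$ is finite, by the extension of the theorems of Gross--Zagier and Kolyvagin to Shimura curves \cite{Zh,YZZ,Ne07,FH}. In that case we put
\[
\fB(\chi)=\frac{D_F^{1/2}\cdot L^{(r)}(E^\chi,1)}{\Omega(E^\chi)\Reg(E^\chi)}\cdot
\frac{(\#E^\chi(F)_{\rm tor})^2}{\#\sha(E^\chi)\prod_v c_v(E^\chi)}.
\]
Here the N\'eron period of an elliptic curve $A/F$ is
\[
\Omega(A)=\prod_{\sigma\mid\infty}\int_{A(F_\sigma)}|\omega|\cdot\prod_{v\nmid\infty}|\omega/\omega_v|_v,
\]
where $\omega$ is any non-zero invariant differential and $\omega_v$ is a N\'eron differential at $v$.

\begin{conj}[Birch and Swinnerton-Dyer formula]\label{conj:BSD}
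We have $\fB(\chi)=1$.
\end{conj}

For a prime $p$ and $x,y\in\C^\times$, write $x\doteq y$ if $x/y$ is algebraic and is a unit at every prime above $p$. By the \emph{$p$-part} of Conjecture~\ref{conj:BSD} we mean the assertion $\fB(\chi)\doteq 1$.

Over $\Q$ the $p$-part is known in wide generality, by work of Kato, Skinner--Urban, W.~Zhang, Jetchev--Skinner--Wan and Burungale--Castella--Skinner, among others \cite{Ka,SU,WZ,JSW,BCS}. A proof of the full formula over $\Q$ in analytic rank at most one has recently been announced \cite{OAI}. Burungale--Flach \cite{BF} proved the full formula in analytic rank zero for a class of CM curves over number fields.

For non-CM curves over totally real fields, the closest results concern a CM quadratic extension $K/F$. Building on work of Bertolini--Darmon, Longo and Nekov\'a\v{r} \cite{BD,Lo,Ne12}, Tamiozzo \cite{Ta21} proved inequalities towards the formula for $E/K$ in analytic rank at most one. H.~Li \cite{Li} recently obtained an equality for semistable $E$ of analytic rank one over $K$, assuming an Iwasawa main conjecture. In both works the $L$-value is divided by an automorphic period. As pointed out in \cite{Ta24,Li}, this leaves open the comparison with the N\'eron period. It also leaves open the passage from $K$ to $F$, for which Kato's Euler system is used when $F=\Q$.

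We consider primes $p$ such that
\begin{equation}\label{ord}\tag{ord}
\text{$E$ has good reduction at every $v\mid p$, and $a_v(E)\not\equiv 0,\pm 1\pmod p$.}
\end{equation}
Our main result deals with both difficulties for all but finitely many such primes, uniformly in the twist.

\begin{thm}\label{thm:main}
Let $E/F$ be a modular elliptic curve satisfying \eqref{mult}. There is a finite set $\cS$ of primes, depending only on $E$, with the following property. Let $p\notin\cS$ satisfy \eqref{ord}, and let $\chi$ be any quadratic character of $F$ of conductor prime to $p\fn$ with $r(\chi)\leq 1$. Then
\[
\fB(\chi)\doteq 1,
\]
that is, the $p$-part of Conjecture~\ref{conj:BSD} holds for $E^\chi$.
\end{thm}

\begin{rem}\hfill
\begin{enumerate}
\item[(i)] By \cite{Se81}, the condition \eqref{ord} holds for a subset of density one of the primes that split completely in $F$. For each $p$ there are infinitely many $\chi$ as in the theorem with $r(\chi)=0$, and infinitely many with $r(\chi)=1$ \cite{FH}.
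\item[(ii)] The content of the theorem is that $\cS$ does not depend on $\chi$. It determines the order of $\sha(E^\chi)[p^\infty]$ for all these twists at once. For a single twist, the assertion for almost all $p$ would only say that $\fB(\chi)$ is algebraic.
\item[(iii)] The theorem falls short of Conjecture~\ref{conj:BSD}. It says nothing about primes in $\cS$ or primes that fail \eqref{ord}, and we do not show that the algebraic number $\fB(\chi)$ is rational. The set $\cS$ consists of an explicit part $\cS_0$ and of finitely many further primes, for which we give no bound.
\end{enumerate}
\end{rem}

\subsection{Dependence on the twist}

Let $\Sigma$ be the set of places of $F$ dividing $2D_F\fn\infty$. By the \emph{type} of a quadratic character $\chi$ we mean the collection of its local components at the places in $\Sigma\smallsetminus\{\fq\}$. There are finitely many types. The finite set $\cS_0$ in the next theorem is defined in \S\ref{ss:setting}.

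\begin{thm}\label{thm:type}
Let $E/F$ be as in Theorem~\ref{thm:main}, and let $p\notin\cS_0$ satisfy \eqref{ord}. Let $\chi$ and $\chi'$ be quadratic characters of the same type and of conductor prime to $p\fn$, with $r(\chi)\leq1$ and $r(\chi')\leq 1$. Then
\[
\fB(\chi)\doteq\fB(\chi').
\]
\end{thm}

Thus for any such $p$, the $p$-part of the formula for all these twists reduces to the case of finitely many twists of rank zero.

\subsection{An application}

Theorem~\ref{thm:main} extends to certain fields with complex places, and to higher rank.

\begin{cor}
Let $E$ and $p$ be as in Theorem~\ref{thm:main}. Let $L/F$ be a multiquadratic extension unramified at the primes dividing $p\fn$, such that $r(\chi)\leq1$ for every character $\chi$ of $\Gal(L/F)$. Then the $p$-part of the Birch and Swinnerton-Dyer formula holds for $E/L$.
\end{cor}

\begin{proof}
The Weil restriction of $E/L$ to $F$ is isogenous to $\prod_\chi E^\chi$. The quotient of the two sides of the formula is invariant under Weil restriction and under isogeny \cite{Mi,Tate}. So for $E/L$ it equals $\prod_\chi\fB(\chi)$.
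\end{proof}

\subsection{About the proofs}

We do not prove an integral comparison of periods. Instead we arrange that only finitely many period ratios occur in the whole family of twists.

Let $\eta$ be the character of a suitable CM extension $K/F$, with $r(\chi)+r(\chi\eta)\leq 1$. We first show that
\begin{equation}\label{eq:intro}
\fB(\chi)\,\fB(\chi\eta)\doteq c_E,
\end{equation}
where $c_E\in\C^\times$ is independent of $\chi$, $\eta$ and $p$ (Proposition~\ref{prop:product}). To keep the constant fixed, we leave the modular form untwisted and let $\chi$ enter through CM points of conductor $\ff(\chi)$. The length of the Selmer group is computed by the level raising induction of Bertolini--Darmon \cite{BD}. As in \cite{Ho,WZ,Ta21}, the induction gives an equality once one knows that a level raised form with trivial Selmer group has a unit toric period.

To prove the latter we use a divisibility of Wan \cite{Wan}. It does not apply directly, since the residual representation is unramified at the level raising primes, and these are inert in $K$. We also need to let primes above $p$ be inert in $K$. We therefore pass to a quadratic extension of $F$ over which all these primes split. The extra factor that appears is removed by an Euler system bound, and the unknown power of $p$ by the vanishing of a $\mu$-invariant. This technique is due to Burungale--Castella--Skinner \cite{BCS}.

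By \eqref{eq:intro}, two twists with a common partner $\chi\eta=\chi'\eta'$ have the same value of $\fB$ up to a unit. Two such steps connect any two characters of the same type, which gives Theorem~\ref{thm:type}. The freedom to let primes above $p$ be inert in $K$ is what allows the types to be independent of $p$.

It remains to see that $\fB(\chi)$ is algebraic for one $\chi$ of each type. We deduce this from Harris's factorization of Petersson norms \cite{Ha} and Waldspurger's formula for closed geodesics on Shimura curves. Period relations of this kind are due to Shimura and Yoshida \cite{Sh,Yo}, and we include a proof in the form that we need.

\section{Periods}

\subsection{Setting}\label{ss:setting}

Let $f$ be the Hilbert newform attached to $E$. Fix an invariant differential $\omega\neq 0$ on $E$. For a real place $\sigma$, let $\Omega_\sigma^{\pm}>0$ be the absolute value of the integral of $\omega$ over a generator of the $\pm$-eigenspace of complex conjugation on $\rH_1(E_\sigma(\C),\Z)$. For a quadratic character $\chi$ put
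\[
\Omega_\chi=\prod_{\sigma\mid\infty}\Omega_\sigma^{\chi_\sigma(-1)}.
\]

For $\fn^-\in\{\cO_F,\fq\}$, consider the quaternion algebra of discriminant $\fn^-$ that is ramified at all real places or at all but a fixed one, with an Eichler order of level $\fn/\fn^-$. One choice of $\fn^-$ gives a finite Shimura set and the other a Shimura curve over $F$. Throughout, we divide by the adelic centre. On the set, let $\varphi_E$ be a primitive $\Z$-valued eigenfunction attached to $f$, with its usual weighted norm $\langle\varphi_E,\varphi_E\rangle\in\Q^\times$. On the curve, fix a non-constant morphism $\pi_E$ to $E$ that kills a multiple of the Hodge class of each component \cite[\S3.2]{YZZ}.

Let $\cS_0$ be the set of primes $p$ for which one of the following fails.
\begin{itemize}
\item[(S1)] $p\geq7$, and $p$ does not divide $D_F$, the class number of $F$, or $\prod_{v\mid\fn}\rN v\,(\rN v^4-1)$.
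\item[(S2)] The action of $G_F$ on $E[p]$ has image ${\rm GL}_2(\F_p)$.
\item[(S3)] For $v\mid\fn$, the curve $E$ has no point of order $p$ over the unramified quadratic extension of $F_v$, and $p\nmid\ord_v(j_E)$ if $\ord_v(j_E)<0$.
\item[(S4)] $\langle\varphi_E,\varphi_E\rangle$ and $\deg\pi_E$ are $p$-adic units, and $\omega$ is a N\'eron differential at the primes above $p$.
\end{itemize}
This set is finite by \cite{Se72}. For $p\notin\cS_0$ of good reduction, the representation $T_pE$ is minimally ramified away from $p$, and $E[p]$ has conductor $\fn$.

Given $p$ and a character $\chi$ of conductor prime to $p\fn$, we call a CM quadratic extension $K/F$, or its character $\eta$, \emph{adapted to $\chi$} if the following hold.
\begin{itemize}
\item The primes in $\Sigma\smallsetminus\{\fq\}$ and the primes dividing $\ff(\chi)$ split in $K$.
\item The primes dividing $p\fq$ are unramified in $K$.
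\item Some finite prime of $F$ ramifies in $K$.
\end{itemize}

\begin{lemma}\label{lem:FH}
Prescribe local quadratic characters at finitely many places other than $\fq$. Then there is a quadratic character $\chi$ with these components, unramified at $\fq$, such that $L(E^\chi,1)\neq0$.
\end{lemma}

\begin{proof}
We may assume that the given places include $\Sigma\smallsetminus\{\fq\}$. At $v\notin\Sigma$ the local root number of $E^\chi$ is $\chi_v(-1)$. So the global root number depends only on the components of $\chi$ in $\Sigma$. By \eqref{mult}, the two unramified choices of $\chi_\fq$ give opposite signs. Choose the one giving $+1$, and apply \cite[Thm.~B]{FH}.
\end{proof}

\subsection{Algebraicity}

Write $x\sim y$ if $x/y\in\overline{\Q}^\times$. All $L$-functions are taken without archimedean factors.

\begin{thm}[Harris]\label{thm:Harris}
We have $\pi^{-d}L(1,\Ad f)\sim\prod_\sigma\Omega_\sigma^+\Omega_\sigma^-$.
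\end{thm}

\begin{proof}
By \eqref{mult}, for each real place $\sigma$ the form $f$ transfers to an arithmetically normalized form $f_\sigma$ on a Shimura curve split at $\sigma$. Since $f$ is special at $\fq$, the factorization theorem of \cite{Ha} gives $\langle f,f\rangle\sim\prod_\sigma\langle f_\sigma,f_\sigma\rangle$. Here the Petersson norms are taken with respect to measures of total volume one. In this normalization $L(1,\Ad f)\sim\pi^{4d}\langle f,f\rangle$. The differential $2\pi i f_\sigma(z)\,dz$ is an algebraic multiple of a pullback of $\omega$, and the area of the curve lies in $\pi\Q$. Hence $\pi^3\langle f_\sigma,f_\sigma\rangle\sim\Omega_\sigma^+\Omega_\sigma^-$.
\end{proof}

\begin{lemma}\label{lem:pair}
Let $\chi$ and $\psi$ be quadratic characters whose signs agree at no more than one real place. If $L(E^\chi,1)L(E^\psi,1)\neq0$, then
\[
L(E^\chi,1)L(E^\psi,1)\sim\Omega_\chi\Omega_\psi.
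\]
\end{lemma}

\begin{proof}
Put $A=E^\chi$. Let $L/F$ be the quadratic extension with character $\eta=\chi\psi$, and let $T$ be the torus $L^\times/F^\times$. Then $L(A/L,1)\neq0$. By the theorems of Tunnell, Saito and Waldspurger \cite[Thms.~1.3 and 1.4]{YZZ}, there is a quaternion algebra $B\supset L$ such that the period $P(\phi)=\int_{[T]}\phi$ does not vanish on the transfer of $f\otimes\chi$ to $B$. As the weight is two, $B$ is split at a real place if and only if $L$ is.

We give volume one to the maximal compact subgroup of $T(F_v)$ at the finite places and at the non-split real places. At a split real place we use $dt/|t|$. Choose a pure tensor $\phi$ with $P(\phi)\neq0$ that is rational at the finite places, and is of lowest weight at a split real place. This is possible because the local toric integral of the matrix coefficient of the lowest weight vector is
\[
\int_0^\infty\frac{4t}{(1+t)^2}\,\frac{dt}{t}=4.
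\]
The other local integrals are algebraic as well. So Waldspurger's formula reads
\begin{equation}\label{eq:Wald}
\frac{|P(\phi)|^2}{\langle\phi,\phi\rangle}\sim{\rm vol}([T])\cdot\frac{\zeta_F(2)\,L(A/L,1)}{L(1,\Ad f)\,L(1,\eta)},
\end{equation}
and $\zeta_F(2)\sim\pi^{2d}$.

If the signs agree nowhere, then $B$ is totally definite. The left side of \eqref{eq:Wald} and ${\rm vol}([T])$ are algebraic, and $L(1,\eta)\sim\pi^d$. Thus $L(A/L,1)\sim\pi^{-d}L(1,\Ad f)$, and Theorem~\ref{thm:Harris} gives the result.

Now suppose that the signs agree at $\sigma$, and put $\epsilon=\chi_\sigma(-1)$. The class number formula gives $L(1,\eta)\sim\pi^{d-1}{\rm vol}([T])$. The algebra $B$ defines a Shimura curve $X$ over $F$. By \cite[\S3.2]{YZZ}, we may take $\phi$ to be the form attached to $j^*\omega_A$, for a morphism $j:X\to A$ and an invariant differential $\omega_A$ defined over $F$. Then $\langle\phi,\phi\rangle\sim\pi^{-1}\Omega_\sigma^+\Omega_\sigma^-$.

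Moreover $P(\phi)\sim\int_Zj^*\omega_A$, where $Z$ is the image in $X_\sigma(\C)$ of $T(F_\sigma)z_0\times T(\mathbb{A}_{F,f})$. In coordinates that diagonalize $T(F_\sigma)$, the orbit $T(F_\sigma)z_0$ is $i\mathbb{R}^\times$, oriented away from $0$. Complex conjugation acts on $X_\sigma(\C)$ by $[z,b]\mapsto[\bar z,b]$, so it fixes the cycle $Z$. Hence $P(\phi)$ is an algebraic multiple of the real period of $A_\sigma$, and so of $\Omega_\sigma^\epsilon$. Now \eqref{eq:Wald} gives
\[
L(A/L,1)\sim\pi^{-d}L(1,\Ad f)\cdot\Omega_\sigma^\epsilon/\Omega_\sigma^{-\epsilon},
\]
and we conclude again by Theorem~\ref{thm:Harris}.
\end{proof}

\begin{prop}\label{prop:alg}
If $r(\chi)=0$, then $\fB(\chi)$ is algebraic.
\end{prop}

\begin{proof}
Put $u(\psi)=L(E^\psi,1)/\Omega_\psi$. Since $\Omega(E^\chi)\sim\Omega_\chi$, we must show that $u(\chi)\sim1$. Number the real places $\sigma_1,\dots,\sigma_d$. By Lemma~\ref{lem:FH}, choose characters $\chi_0=\chi,\chi_1,\dots,\chi_d$ and $\psi_1,\dots,\psi_d$ with non-zero central values and the following signs. The signs of $\chi_i$ and $\chi_{i-1}$ differ exactly at $\sigma_i$, and the signs of $\psi_i$ are opposite to those of $\chi_i$.

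Lemma~\ref{lem:pair} gives $u(\chi_{i-1})u(\psi_i)\sim1\sim u(\chi_i)u(\psi_i)$ for each $i$, and so $u(\chi_0)\sim u(\chi_d)$. It also gives $u(\chi_0)u(\chi_d)\sim1$. Therefore $u(\chi)^2\sim1$.
\end{proof}

\section{Iwasawa theory over CM fields}

In this section and the next, we fix a prime $p\notin\cS_0$ satisfying \eqref{ord}, a quadratic character $\chi$ of conductor $\ff$ prime to $p\fn$, and a CM extension $K/F$ adapted to $\chi$. Put $A=E^\chi$. We also fix an isomorphism $\C\simeq\overline{\Q}_p$, and write $|\cdot|_p$ for the resulting absolute value on $\C$.

\subsection{The anticyclotomic divisibility}

Let $h$ be a Hilbert newform over $F$ of parallel weight two, trivial character and level $\fM$. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$. Let $T_h$ be a lattice in the self-dual Galois representation of $h$, and put $W_h=T_h\otimes\Q_p/\Z_p$.

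\begin{hyp}\label{H}\hfill
\begin{itemize}
\item[(H1)] $T_h/\varpi\simeq A[p]\otimes\cO/\varpi$, the level $\fM$ is prime to $p$, and $a_v(h)\equiv a_v(A)\pmod\varpi$ for $v\mid p$.
\item[(H2)] $\fM=\fM^+\fM^-$. The primes dividing $\fM^+$ split in $K$, and at each of them $h$ and $A[p]$ have the same conductor.
\item[(H3)] $\fM^-$ is a square-free product of primes $v$ that are inert in $K$ and satisfy $\rN v\not\equiv\pm1\pmod p$. Their number has the parity of $d$.
\end{itemize}
\end{hyp}

Under this hypothesis $h$ transfers to an $\cO$-valued function $\varphi_h\not\equiv0\pmod\varpi$ on the Shimura set of discriminant $\fM^-$ and level $\fM^+$. Let $P(h)$ be the sum of $\varphi_h$ over the translates of a CM point of conductor one by ${\rm Pic}(\cO_K)/{\rm Pic}(\cO_F)$.

Fix a prime $\fp\mid p$ of $F$. Let $K_\infty/K$ be the anticyclotomic $\Z_p^{[F_\fp:\Q_p]}$-extension unramified outside $\fp$. Put $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\cO[\![\Gamma]\!]$. Let $\Sel(K_\infty,W_h)$ be the group of classes in $\rH^1(K_\infty,W_h)$ that are locally trivial away from $p$, and that at the primes above $p$ vanish in the cohomology of the unramified quotient of $W_h$. Let $X(h)$ be its Pontryagin dual.

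\begin{thm}[Hung]\label{thm:Hung}
Assume Hypothesis~\ref{H}. There is an element $\theta_h\in\Lambda$ with the following properties.
\begin{itemize}
\item[(a)] Its value at the trivial character is $P(h)$ times a unit.
\item[(b)] There is a constant $C>0$ such that $|\theta_h(\nu)|_p^2=C\,|\rN\fp^sL(h/K,\nu,1)|_p$ for all finite order characters $\nu$ of $\Gamma$ of conductor $\fp^s$ with $s\geq1$.
\item[(c)] $\theta_h\not\equiv0\pmod\varpi$.
\end{itemize}
\end{thm}

\begin{proof}
See \cite{Hu}, which extends work of Vatsal and Chida--Hsieh; the results are recalled in \cite[\S1.1]{Wang}. The $p$-adic multiplier in (a) is a unit by \eqref{ord}.
\end{proof}

\begin{thm}[H.~Wang]\label{thm:Wang}
Assume Hypothesis~\ref{H}. Then $X(h)$ is $\Lambda$-torsion and $\theta_h^2\in{\rm ch}_\Lambda(X(h))$.
\end{thm}

\begin{proof}
This is \cite[Thm.~1 and Cor.~1]{Wang}. The conditions (CR$^+$), (PO) and ($\fn^+$-min) of that paper follow from Hypothesis~\ref{H}, \eqref{ord}, (S1) and (S2). Ihara's lemma, which is assumed there, is proved in \cite{MS} for residual representations with image containing ${\rm SL}_2(\F_p)$.
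\end{proof}

\subsection{Wan's divisibility}

Let $F'$ be a totally real field of even degree in which $p$ is unramified, and let $M/F'$ be a CM quadratic extension. Let $\Gamma_M$ be the Galois group of the compositum of the cyclotomic and anticyclotomic $\Z_p$-extensions of $M$. Let $g$ be an ordinary newform over $F'$ of parallel weight two, trivial character and level prime to $p$, with residual representation $\bar\rho$. Let $\mathbb{I}$ be the normal coefficient ring of the parallel weight Hida family through $g$. Write $\mathbf{X}$ for the dual of the ordinary Selmer group of this family over $\mathbb{I}[\![\Gamma_M]\!]$, and $\mathbf{L}$ for its $p$-adic $L$-function.

\begin{thm}[Wan]\label{thm:Wan}
Assume the following.
\begin{itemize}
\item[(i)] The primes of $F'$ that divide $p$ or the level of $g$, or that are ramified over $\Q$, split in $M$. Some finite prime ramifies in $M/F'$.
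\item[(ii)] $\bar\rho$ is $p$-distinguished, and is absolutely irreducible on $G_M$ and on $G_{F'(\zeta_p)}$.
\item[(iii)] $\bar\rho$ has a minimal modular lift.
\item[(iv)] $\rN w\not\equiv-1\pmod p$ for every prime $w$ at which $\bar\rho$ is absolutely irreducible on the decomposition group but not on inertia.
\end{itemize}
Then ${\rm ch}(\mathbf{X})\subset(\mathbf{L})$ in $\mathbb{I}[\![\Gamma_M]\!]$.
\end{thm}

\begin{proof}
This is the case of \cite[Thm.~3]{Wan} in which the level has no inert prime. See also \cite[\S3]{BCS} for the hypotheses.
\end{proof}

We only need the absolute value of the interpolation formula \cite[Thm.~82]{Wan}. Suppose that no unit root of $g$ at a prime above $p$ is congruent to $1$, so that the modified Euler factors are units. Then there is a constant $C'>0$ such that
\begin{equation}\label{eq:interp}
|\mathbf{L}(g,\nu)|_p=C'\,|\rN\mathfrak{c}\cdot L(g/M,\nu,1)|_p
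\end{equation}
for every anticyclotomic character $\nu$ of $\Gamma_M$ of finite order and conductor $\mathfrak{c}\subset\cO_{F'}$.

\subsection{Base change}

The proof of the next proposition adapts the base change argument of \cite[\S5]{BCS}.

\begin{prop}\label{prop:unit}
Assume Hypothesis~\ref{H}. If $X(h)=0$, then $P(h)\in\cO^\times$.
\end{prop}

\begin{proof}
\emph{Step 1: the auxiliary field.} Let $\Sigma'$ be the set of primes of $F$ that divide $2pD_F\fM$ or ramify in $K$. By Dirichlet's theorem for ray classes, there is a totally positive $a\in F^\times$ with the following properties.
\begin{itemize}
\item $F_v(\sqrt a)$ is the unramified quadratic extension if $v\in\Sigma'$ is inert in $K$.
\item $a$ is a square at the other primes of $\Sigma'$.
\item Outside $\Sigma'$, the valuation of $a$ is odd at exactly one prime $\fr$.
\end{itemize}
The character $\eta$ of $K/F$ satisfies $\eta_v(a)=1$ for all places $v\neq\fr$. By the product formula $\eta_\fr(a)=1$, so $\fr$ splits in $K$.

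Put $F'=F(\sqrt a)$ and $M=KF'$, and let $\eta'$ be the character of $F'/F$. It has conductor $\fr$. So $K$ is adapted to $\chi\eta'$, and $h'=h\otimes\eta'$ satisfies Hypothesis~\ref{H} for that character.

Theorem~\ref{thm:Wan} applies to the base change $g$ of $h$ to $F'$. Indeed, (i) holds by the choice of $a$, and (ii) holds by (S2) and because $p$ is unramified in $F'$. The curve $A/F'$ gives the lift in (iii), by (S3). A prime as in (iv) lies above a prime dividing $\fn$, so (iv) follows from (S1).

\emph{Step 2: specialization.} Let $\mathfrak{a}$ be the kernel of the surjection $\mathbb{I}[\![\Gamma_M]\!]\to\Lambda$ given by $g$ and by $\Gamma_M\to\Gal(MK_\infty/M)=\Gamma$. Let $\cL\in\Lambda$ be the image of $\mathbf{L}$. The Fitting ideal is contained in the characteristic ideal and commutes with base change. So Theorem~\ref{thm:Wan} gives
\begin{equation}\label{eq:Fitt}
{\rm Fitt}_\Lambda(\mathbf{X}/\mathfrak{a}\mathbf{X})\subset(\cL).
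\end{equation}

Let $\mathbf{W}$ be the discrete Galois module defining $\mathbf{X}$, and put $W=\mathbf{W}[\mathfrak{a}]=T_h\otimes\Lambda^\vee$. By residual irreducibility, the dual of $\mathbf{X}/\mathfrak{a}\mathbf{X}$ is a submodule of $\rH^1(M,W)$. We check that a fixed power of $p$ multiplies it into $\Sel(MK_\infty,W_h)$.

For $w\mid p$, let $W^-$ and $\mathbf{W}^-$ be the ordinary quotients. They have no residual invariants by \eqref{ord}, so $\rH^1(M_w,W^-)$ injects into $\rH^1(I_w,\mathbf{W}^-)$. For $w\nmid p$, consider the groups
\[
\ker\bigl(\rH^1(I_w,W)\to\rH^1(I_w,\mathbf{W})\bigr)\quad\text{and}\quad\rH^1(M_w^{\rm ur}/M_w,W^{I_w}).
\]
Both vanish if $g$ is unramified at $w$, and are killed by a power of $p$ otherwise. For the first, this is because the rank of the inertia coinvariants in a Hida family does not jump at arithmetic points \cite[\S12.7]{Ne06}. For the second, it is because $1$ is not an eigenvalue of Frobenius on $T_h^{I_w}$, by purity. This proves the claim.

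Since $p$ is odd, the dual of $\Sel(MK_\infty,W_h)$ is $X(h)\oplus X(h')=X(h')$. Hence $\mathbf{X}/\mathfrak{a}\mathbf{X}$ is a quotient of $X(h')$ after inverting $p$. Compare \eqref{eq:Fitt} with Theorem~\ref{thm:Wang} for $h'$ at each height one prime of $\Lambda[1/p]$. This gives
\begin{equation}\label{eq:div}
\theta_{h'}^2=\cL\cdot b\quad\text{for some }b\in\Lambda[1/p].
\end{equation}

\emph{Step 3: removing the second factor.} Let $\nu$ be a character of $\Gamma$ of conductor $\fp^s$ with $s\geq1$. We have $L(g/M,\nu,1)=L(h/K,\nu,1)L(h'/K,\nu,1)$, and the conductor of $\nu$ over $F'$ has norm $\rN\fp^{2s}$. By \eqref{eq:interp} and Theorem~\ref{thm:Hung}(b), the number $|\cL(\nu)|_p$ is a fixed positive multiple of $|\theta_h(\nu)\theta_{h'}(\nu)|_p^2$.

Write $b\,\theta_h^2=\varpi^ke$, with $e\in\Lambda$ non-zero modulo $\varpi$. By \eqref{eq:div}, the value $|e(\nu)|_p$ is the same for all such $\nu$ with $\theta_{h'}(\nu)\neq0$. By Theorem~\ref{thm:Hung}(c), the product $e\,\theta_{h'}$ is non-zero modulo $\varpi$. It remains so on some quotient of $\Gamma$ isomorphic to $\Z_p$: this follows by induction on the rank, since it has only finitely many prime factors of the form $\gamma-1$ modulo $\varpi$.

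Let $\nu$ run through characters of this quotient of increasing order. By the Weierstrass preparation theorem, $|e(\nu)|_p$ and $|\theta_{h'}(\nu)|_p$ both tend to $1$. So the constant value of $|e(\nu)|_p$ is $1$, and $e$ is a unit of $\Lambda$. Thus $\theta_h$ is a unit in $\Lambda[1/p]$. By Theorem~\ref{thm:Hung}(c) it is a unit in $\Lambda$, and part (a) of that theorem completes the proof.
\end{proof}

\section{CM points and Selmer groups}

We keep $p$, $\chi$, $K$ and $A=E^\chi$ as above. Put $\fn^-=\fq$ if $\fq$ is inert in $K$, and $\fn^-=\cO_F$ otherwise. In this section the level away from the auxiliary primes is always that of $E$.

\subsection{Admissible primes}

Fix $m\geq1$ and put $R=\Z/p^m$. We call a prime $\ell\nmid p\fn\ff$ of $F$ \emph{admissible} if it is inert in $K$ and
\[
\rN\ell\not\equiv\pm1\pmod p,\qquad a_\ell(E)\equiv\pm(\rN\ell+1)\pmod{p^{2m}}.
\]
Over $K_\ell$ we then have $A[p^m]\simeq E[p^m]\simeq R\oplus R(1)$. Accordingly
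\[
\rH^1(K_\ell,A[p^m])=\rH^1_{{\rm fin},\ell}\oplus\rH^1_{{\rm ord},\ell}.
\]
The two summands are free of rank one over $R$. They are isotropic and dual to each other under the local Tate pairing, which is symmetric.

For a finite set $S$ of admissible primes, let $\Sel_S\subset\rH^1(K,A[p^m])$ be defined by $\rH^1_{{\rm ord},\ell}$ at $\ell\in S$ and by the Kummer condition elsewhere. There is no condition at a prime $w\mid\fn\ff$, because $\rH^1(K_w,A[p^m])=0$. This follows from (S3) if $w\mid\fn$, and from the ramification of $\chi$ if $w\mid\ff$. We write $S\ell$ for $S\cup\{\ell\}$.

\begin{lemma}\label{lem:Sel}\hfill
\begin{itemize}
\item[(a)] For every $c\in\rH^1(K,A[p^m])$ there are infinitely many admissible $\ell$ such that $\loc_\ell(c)$ has the same order as $c$.
\item[(b)] Suppose that $\ell\notin S$ and $\loc_\ell(\Sel_S)=p^j\rH^1_{{\rm fin},\ell}$, with $0\leq j\leq m$. Then
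\[
\loc_\ell(\Sel_{S\ell})=p^{m-j}\rH^1_{{\rm ord},\ell},\qquad\len\Sel_{S\ell}=\len\Sel_S+2j-m.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (a), apply the Chebotarev argument of \cite[Thm.~3.2]{BD} (see \cite[Thm.~7.2]{Wang}) to a multiple of $c$ of order $p$. This uses only (S2) and the linear disjointness of $K$ and $F(A[p^\infty])$.

For (b), relax the condition at $\ell$, and let $V\subset R\oplus R$ be the image of the resulting Selmer group under $\loc_\ell$. By Poitou--Tate duality $V=V^\perp$. Since $V\cap(R\oplus0)=p^jR$, the second projection of $V$ is $p^{m-j}R$. If $(x,p^{m-j})\in V$, then isotropy gives $2p^{m-j}x=0$, so $x\in p^jR$. Hence $V=p^jR\oplus p^{m-j}R$, and both assertions follow.
\end{proof}

\subsection{Reciprocity laws}

Let $X_S$ be the Shimura set or curve of discriminant $\fn^-\prod_{\ell\in S}\ell$ and level $\fn/\fn^-$. We call $S$ \emph{definite} or \emph{indefinite} accordingly. Let $I$ be the ideal of the Hecke algebra generated by $p^m$ and the elements $T_v-a_v(E)$, for $v\nmid\fn$ and $v\notin S$. Put $\fm=(I,p)$. Define
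\[
M_S=\Z_p[X_S]_\fm\quad\text{or}\quad M_S=(T_pJ_S)_\fm
\]
in the definite and indefinite cases respectively, where $J_S$ is the Jacobian of $X_S$.

Let $H/K$ be the ring class field with Galois group $G=\widehat K^\times/K^\times\widehat F^\times\widehat{\cO}_\ff^\times$, where $\cO_\ff=\cO_F+\ff\cO_K$. The character $\xi=\chi\circ\rN_{K/F}$ factors through $G$, and admissible primes split completely in $H/K$. Let $x_S$ be a CM point of conductor $\ff$ on $X_S$. It is unique up to the action of $G$ and the Atkin--Lehner involutions. We use the following known facts, in which $\ell\notin S$ is admissible.

\begin{itemize}
\item[(G1)] \emph{Multiplicity one} \cite[Thm.~1.1]{Ma}. The dimension of $M_S/\fm M_S$ is at most one if $S$ is definite, and at most two otherwise. Here we use that the level is minimal for $E[p]$, and that $\rN v\not\equiv\pm1\pmod p$ for $v\mid\fn$ and for $v\in S$.

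\item[(G2)] \emph{\v{C}erednik--Drinfeld uniformization} (see \cite[\S1]{Ne12}). Let $S$ be definite. Then $J_{S\ell}$ has split toric reduction over $K_\ell$. Its component group $\Phi$ satisfies
\[
\Phi_\fm\simeq M_S/\bigl(T_\ell^2-(\rN\ell+1)^2\bigr)M_S.
\]
For suitable base points, $x_{S\ell}^\tau$ specializes to the class of $x_S^\tau$ for all $\tau\in G$.

\item[(G3)] \emph{Supersingular reduction and Ihara's lemma} (see \cite{Lo}, \cite[\S6]{Wang} and \cite{MS}). Let $S$ be indefinite. The supersingular points of $X_S$ at $\ell$ are rational over $k_\ell=\cO_K/\ell$, and are identified with $X_{S\ell}$. For suitable base points, $x_S^\tau$ reduces to $x_{S\ell}^\tau$ for all $\tau\in G$. The induced map $M_{S\ell}\to(J_S(k_\ell)\otimes\Z_p)_\fm$ is surjective.
\end{itemize}
As $\fm$ is not Eisenstein, divisors have degree zero on each component after localization at $\fm$.

The next proposition gives the two reciprocity laws of \cite{BD}. We recall how they follow from these facts, since we need them for the character $\xi$ and for either sign.

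\begin{prop}\label{prop:rec}
For definite $S$ there is an isomorphism $\varphi_S:M_S/I\to R$, and for indefinite $S$ there is an isomorphism $M_S/I\simeq E[p^m]$ of $G_F$-modules. In the two cases put
\[
\lambda_S=\sum_{\tau\in G}\xi(\tau)\varphi_S(x_S^\tau)\in R,\qquad
\kappa_S={\rm cor}_{H/K}\,\delta(x_S)\in\rH^1(K,A[p^m]),
\]
where $\delta(x_S)\in\rH^1(H,E[p^m])=\rH^1(H,A[p^m])$ is the Kummer class. Then $\kappa_S\in\Sel_S$. Up to units of $R$, for $\ell\notin S$ we have
\[
\loc_\ell(\kappa_{S\ell})=\lambda_S\quad\text{if $S$ is definite},\qquad
\loc_\ell(\kappa_S)=\lambda_{S\ell}\quad\text{if $S$ is indefinite}.
\]
\end{prop}

\begin{proof}
By (G1), $M_S$ is free of rank one or two over the Hecke algebra that acts faithfully on it. So the isomorphisms exist as soon as the eigenvalues of $E$ modulo $p^m$ factor through that algebra. In the indefinite case we also use that a residually absolutely irreducible representation is determined by its traces. The isomorphisms are unique up to units, and the Atkin--Lehner involutions act on $M_S/I$ by signs. Thus $\lambda_S$ and $\kappa_S$ are well defined up to units.

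We argue by induction on $\#S$. For $S=\emptyset$ the isomorphism is given by $\varphi_E$ or by $\pi_E$, in view of (S4).

Let $S$ be definite. By (G2), $\varphi_S$ factors through $\Phi_\fm$, so the eigenvalues factor through the Hecke algebra of $J_{S\ell}$. Hence $M_{S\ell}/I\simeq E[p^m]$. The toric part of $M_{S\ell}$ maps onto the summand $R(1)$. So the Kummer image of $J_{S\ell}(K_\ell)$ is exactly $\rH^1_{{\rm ord},\ell}$. The Kummer map factors through $\Phi$, because $p\nmid\rN\ell^2-1$. We obtain a Hecke equivariant surjection $M_S\to\Phi_\fm\to\rH^1_{{\rm ord},\ell}\simeq R$, which must be a unit times $\varphi_S$. The first law follows from (G2).

Let $S$ be indefinite. By (G3), the composite
\[
M_{S\ell}\to(J_S(k_\ell)\otimes\Z_p)_\fm=\rH^1(k_\ell,M_S)\to\rH^1_{{\rm fin},\ell}\simeq R
\]
is surjective. We take it as $\varphi_{S\ell}$, and the second law follows.

We have seen that $\kappa_S$ is ordinary at the primes of $S$. At the other primes not dividing $\fn\ff$, the Jacobian has good reduction and $H/K$ is unramified. So $\kappa_S$ is unramified there away from $p$, and comes from flat cohomology above $p$. The latter is the Kummer condition for $A$, since finite flat models over an unramified base are unique by Raynaud's theorem.
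\end{proof}

\subsection{Primitivity}

\begin{prop}\label{prop:prim}
If $S$ is definite and $\Sel_S=0$, then $\lambda_S\in R^\times$.
\end{prop}

\begin{proof}
Choose an eigenform $g$ of characteristic zero occurring in $M_S$, with a primitive $\cO$-valued eigenfunction $\varphi$ on $X_S$. By (G1), $\varphi$ is congruent modulo $\varpi$ to a unit times $\varphi_S$. So it suffices to show that $\sum_\tau\xi(\tau)\varphi(x_S^\tau)$ is a unit. Since $E[p]$ has conductor $\fn$, the form $g$ is new of level $\fn\prod_{\ell\in S}\ell$. Its twist $h=g\otimes\chi$ satisfies Hypothesis~\ref{H}, with $\fM^+=\ff^2\fn/\fn^-$.

\emph{Step 1: $X(h)=0$.} A class in $\Sel(K_\infty,W_h)$ that is killed by the maximal ideal of $\Lambda$ comes from a class $c\in\rH^1(K,A[p])\otimes\cO/\varpi$, by residual irreducibility. We check its local conditions.
\begin{itemize}
\item At $w\nmid p\fM$ the class $c$ is unramified, and at $w\mid\fn\ff$ there is no condition.
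\item At $w\mid p$ the unramified quotient of $A[p]$ has no invariants, by \eqref{ord}. So $c$ vanishes in the cohomology of this quotient, and this is the Kummer condition.
\item A prime $\ell\in S$ splits completely in $K_\infty/K$, and over $K_\ell$ the module $W_h$ has a quotient of corank one with trivial action. The cohomology of the $\varpi$-torsion of this quotient injects into that of the quotient. So $c$ is ordinary at $\ell$.
\end{itemize}
Thus $c\in\Sel_S[p]\otimes\cO/\varpi=0$. Hence $X(h)=0$, and $P(h)$ is a unit by Proposition~\ref{prop:unit}.

\emph{Step 2: untwisting.} Let $B$ be the quaternion algebra defining $X_S$. A prime $v\mid\ff$ splits in $K$, and we identify $B_v$ with ${\rm M}_2(F_v)$ so that $K_v$ is the diagonal. Let $\varpi_v$ be a uniformizer, put $e=\ord_v\ff$, and write $n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Define
\[
(R_v\psi)(b)=\sum_{a\in(\cO_{F,v}/\varpi_v^e)^\times}\chi_v(a)\,\psi\bigl(b\,n(a\varpi_v^{-e})\bigr),\qquad
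\varphi'=(\chi\circ{\rm nr})\cdot\Bigl(\prod_{v\mid\ff}R_v\Bigr)\varphi.
\]
This is the usual twisting operator, so $\varphi'$ has level $\fM^+$ and is a multiple of $\varphi_h$.

We claim that $\varphi'\not\equiv0\pmod\varpi$. Let $\psi$ be an $\overline{\F}_p$-valued form invariant under ${\rm GL}_2(\cO_{F,v})$, with $R_v\psi=0$. Decompose $\psi$ under the characters of $\varpi_v^{-e}\cO_{F,v}/\cO_{F,v}$, acting through $n$. The operator $R_v$ kills the imprimitive components and multiplies the primitive ones by non-zero Gauss sums. So the primitive components vanish, and $\psi$ is invariant under $n(\varpi_v^{-1}\cO_{F,v})$. It is then invariant under ${\rm SL}_2(F_v)$, and by strong approximation it factors through the reduced norm. A non-zero eigenform with irreducible Galois representation cannot do this. Applying the $R_v$ one at a time proves the claim.

We may therefore take $\varphi_h=\varphi'$. The element $\prod_{v\mid\ff}n(\varpi_v^{-e})$ moves a CM point of conductor one to a CM point $x_S$ of conductor $\ff$. The translate of $x_S$ by ${\rm diag}(a,1)\in K_v^\times$ is given by $n(a\varpi_v^{-e})$, and $\xi({\rm diag}(a,1))=\chi_v(a)$. Hence
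\[
P(h)=\pm\,\#\ker\bigl((\cO_F/\ff)^\times\to G\bigr)\cdot\sum_{\tau\in G}\xi(\tau)\varphi(x_S^\tau).
\]
As $P(h)$ is a unit, so is the sum.
\end{proof}

\subsection{The order of the Tate--Shafarevich group}

Suppose that $r=r(\chi)+r(\chi\eta)\leq1$. Then the empty set is definite if $r=0$ and indefinite if $r=1$. In the two cases put
\[
y=\sum_{\tau\in G}\xi(\tau)\varphi_E(x_\emptyset^\tau)\in\Z,\qquad
y=\sum_{\tau\in G}\xi(\tau)\pi_E(x_\emptyset^\tau)\in A(K).
\]
The explicit Waldspurger and Gross--Zagier formulas \cite[Thms.~1.5 and 1.8]{CST} give
\begin{equation}\label{eq:CST}
L^{(r)}(A/K,1)\doteq C_f\cdot
\begin{cases}y^2&\text{if }r=0,\\ \hat h_K(y)&\text{if }r=1.\end{cases}
\end{equation}
Here $\hat h_K$ is the N\'eron--Tate height over $K$, and $C_f=(8\pi^2)^d(f,f)_{U_0(\fn)}$ depends only on $f$. The factors that we have suppressed are products of powers of $2$, $|D_K|^{1/2}$, $\rN\ff$, a unit index for $K/F$, the class number of $F$, and $\langle\varphi_E,\varphi_E\rangle$ or $\deg\pi_E$. All are units at $p$. In particular $y$ is not torsion.

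Let $t$ be the $p$-adic valuation of $y$ if $r=0$, and of the index $[A(K):\Z y]$ if $r=1$.

\begin{prop}\label{prop:length}
We have $\len\sha(A/K)[p^\infty]=2t$.
\end{prop}

\begin{proof}
Take $m$ larger than $t$ and than the length of $\sha(A/K)[p^\infty]$. For definite $S$ put $s_S=\len\Sel_S$ and $t_S=\ord_p\lambda_S$. We first show, by induction on $s_S$, that
\begin{equation}\label{eq:ind}
s_S<m\ \text{ and }\ t_S<m\quad\Longrightarrow\quad s_S=2t_S.
\end{equation}
The case $s_S=0$ is Proposition~\ref{prop:prim}.

Otherwise let $p^a$ be the exponent of $\Sel_S$, so that $1\leq a<m$. By Lemma~\ref{lem:Sel}(a), choose $\ell$ such that $\loc_\ell(\Sel_S)$ has order $p^a$. By part (b),
\[
\loc_\ell(\Sel_{S\ell})=p^a\rH^1_{{\rm ord},\ell},\qquad\len\Sel_{S\ell}=s_S+m-2a.
\]
Choose $c\in\Sel_{S\ell}$ with $\loc_\ell(c)=p^a$. Then $\Sel_{S\ell}=Rc+N$, where $N=\ker(\loc_\ell)\subset\Sel_S$ is killed by $p^a$.

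The class $c$ has order $p^m$. Indeed, the primes of $S\ell$ satisfy the level raising congruence modulo $p^{2m}$. So we can form the same Selmer groups for $A[p^{2m}]$, and ours are their $p^m$-torsion subgroups. The group attached to $S$ does not change, since $a<m$. Lemma~\ref{lem:Sel}(b) modulo $p^{2m}$ shows that the group attached to $S\ell$ has an element of order at least $p^{2m-a}$. So $\Sel_{S\ell}$ has an element of order $p^m$, and this forces $c$ to have order $p^m$.

By the first reciprocity law, $t_S\geq a$ and $\kappa_{S\ell}\in p^{t_S-a}R^\times c+N$. Choose $\ell'$ such that $\loc_{\ell'}(c)$ has order $p^m$. Lemma~\ref{lem:Sel}(b) gives $s_{S\ell\ell'}=s_S-2a$. We have $\loc_{\ell'}(N)\subset p^{m-a}R$ and $t_S-a<m-a$. So the second reciprocity law gives $t_{S\ell\ell'}=t_S-a$. The induction hypothesis for $S\ell\ell'$ now gives \eqref{eq:ind}.

If $r=0$, apply \eqref{eq:ind} to $S=\emptyset$. If $r=1$, let $c$ be the Kummer class of a generator of $A(K)\otimes\Z_p$. It has order $p^m$, and $\kappa_\emptyset\in p^tR^\times c$. Choose $\ell$ such that $\loc_\ell(c)$ has order $p^m$. Then $t_{\{\ell\}}=t$ by the second law, and
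\[
s_{\{\ell\}}=\len\Sel_\emptyset-m=\len\sha(A/K)[p^\infty]
\]
by Lemma~\ref{lem:Sel}(b). Apply \eqref{eq:ind} to $S=\{\ell\}$.
\end{proof}

\section{Separating the twists}

\subsection{The product formula}

Put $c_E=C_f/\prod_\sigma\Omega_\sigma^+\Omega_\sigma^-$.

\begin{prop}\label{prop:product}
Let $p\notin\cS_0$ satisfy \eqref{ord}. Let $\chi$ have conductor prime to $p\fn$, and let $\eta$ be adapted to $\chi$. If $r(\chi)+r(\chi\eta)\leq1$, then
\[
\fB(\chi)\,\fB(\chi\eta)\doteq c_E.
\]
\end{prop}

\begin{proof}
Let $\psi$ be $\chi$ or $\chi\eta$. It corresponds to $F(\sqrt a)$ for some $a$ that is a unit above $p$. The differential $\omega/\sqrt a$ on $E^\psi$ is then a N\'eron differential above $p$, and so $\Omega(E^\psi)\doteq\Omega_\psi$. As $\eta$ is totally odd, $\Omega_\chi\Omega_{\chi\eta}=\prod_\sigma\Omega_\sigma^+\Omega_\sigma^-$.

The torsion subgroup of $E^\psi(F)$ has order prime to $p$, by (S2). The Tamagawa numbers of $E^\psi$ are at most $4$ at the additive primes, and are prime to $p$ at the multiplicative primes by (S3). Since $p$ is odd, the groups $A(K)\otimes\Z_p$ and $\sha(A/K)[p^\infty]$ are the direct sums of the corresponding groups for $E^\chi$ and $E^{\chi\eta}$. Therefore
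\[
\fB(\chi)\,\fB(\chi\eta)\doteq
\frac{L^{(r)}(A/K,1)}{\prod_\sigma\Omega_\sigma^+\Omega_\sigma^-\cdot\Reg(A/K)\cdot\#\sha(A/K)[p^\infty]}.
\]
By \eqref{eq:CST}, the numerator is $C_f\,p^{2t}\Reg(A/K)$ up to a unit. The result follows from Proposition~\ref{prop:length}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Suppose first that no prime outside $\Sigma$ divides both $\ff(\chi)$ and $\ff(\chi')$. By Lemma~\ref{lem:FH}, choose a quadratic character $\psi$ with $L(E^\psi,1)\neq0$ and the following local components.
\begin{itemize}
\item It agrees with $\chi$ and $\chi'$ at the finite places of $\Sigma\smallsetminus\{\fq\}$, and has the opposite sign at every real place.
\item It agrees with $\chi$ at the primes dividing $\ff(\chi)$, and with $\chi'$ at the primes dividing $\ff(\chi')$.
\item It is unramified at the primes dividing $p\fq$.
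\item It is ramified at some prime not mentioned so far.
\end{itemize}
These conditions are compatible by our assumption. Then $\chi\psi$ is adapted to $\chi$, and $\chi'\psi$ is adapted to $\chi'$. Proposition~\ref{prop:product} gives
\[
\fB(\chi)\,\fB(\psi)\doteq c_E\doteq\fB(\chi')\,\fB(\psi),
\]
and so $\fB(\chi)\doteq\fB(\chi')$.

In general, Lemma~\ref{lem:FH} gives a character $\chi''$ of the same type with $r(\chi'')=0$. We may take it to be unramified at the primes dividing $p\fq$, and at the primes outside $\Sigma$ that divide $\ff(\chi)\ff(\chi')$. The first case gives $\fB(\chi)\doteq\fB(\chi'')\doteq\fB(\chi')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each of the finitely many types that are unramified at the primes dividing $\fn$, use Lemma~\ref{lem:FH} to fix a character $\chi_i$ of that type, of conductor prime to $\fn$, with $r(\chi_i)=0$. These choices do not involve $p$. By Proposition~\ref{prop:alg}, each $\fB(\chi_i)$ is a non-zero algebraic number.

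Let $\cS$ consist of $\cS_0$, the primes dividing $\prod_i\rN\ff(\chi_i)$, and the primes above which some $\fB(\chi_i)$ is not a unit. This is a finite set. Let $p$ and $\chi$ be as in the theorem, and let $\chi_i$ have the type of $\chi$. Then Theorem~\ref{thm:type} gives
\[
\fB(\chi)\doteq\fB(\chi_i)\doteq1.\qedhere
\]
\end{proof}

\end{document}
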